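\documentclass[12pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\alg}[1]{\mathbb{#1}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\simc}{\mathrm{sc}}
\newcommand{\et}{e_{\mathrm{tame}}}
\newcommand{\Fl}{\overline{\mathbb{F}}_\ell}
\newcommand{\wG}{\widehat{G}}
\newcommand{\wM}{\widehat{M}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
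\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Gys}{Gys}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cInd}{c-Ind}

\begin{document}

\title{Recognizing Yu's Supercuspidal Representations via a Restriction to Wild Inertia}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $F$ be a non-archimedean local field of odd residual characteristic $p$, and let $\alg G$ be a tamely ramified connected reductive $F$-group with $p\nmid|\pi_1(\alg G_\der)|$. For small $p$, Yu's construction produces only some of the supercuspidal representations of $\alg G(F)$. We show how to recognize them from their Fargues--Scholze parameters. If the image of each wild ramification group has a Levi subgroup as its centralizer, and $p$ is good for the centralizer of wild inertia, then the representation arises from Yu's construction. The prime $p$ may be bad for $\alg G$. When $p$ is good for $\alg G$, this and a theorem of Cotner and Feng characterize Yu's representations, and show that no packet contains both a Yu and a non-Yu supercuspidal representation. We also answer a question of Bourgeois on restriction to subgroups containing $\alg G_\der$.
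\end{abstract}

\tableofcontents

\section{Introduction}

Let $\alg G$ be a connected reductive group over a non-archimedean local field $F$ of odd residual characteristic $p$, split over a tame extension, and let $G=\alg G(F)$. Much of what is known about supercuspidal representations of $G$ is known for those constructed by Yu \cite{Yu}. If $p$ does not divide the order of the Weyl group $W$, there are no others \cite{Kim,Fi}. For smaller $p$ there usually are others, and one would like to know what distinguishes Yu's representations from them. Bourgeois \cite{Bou} described the restriction of Yu's representations to a subgroup $H$ containing the derived group. She asked whether a component of $\pi|_H$ can arise from Yu's construction when $\pi$ does not and, more broadly, in what sense these representations form a closed class.

For $\mathrm{GL}(n)$ there is an answer on the Galois side: the relevant representations are those for which the wild inertia group $P_F$ acts by a sum of characters \cite{BH}. For symplectic groups, the action of $P_F$ in Arthur's parameters is described in \cite{BHS}. For general $\alg G$, Fargues and Scholze \cite{FS} attach a parameter to every irreducible representation $\pi$, and we write $\nu_\pi:P_F\to\wG$ for its restriction to $P_F$. Cotner and Feng \cite{CF} computed $\nu_\pi$ for Yu's representations. The result is \emph{of Levi type}: the image of every wild ramification group has a Levi subgroup as its centralizer. Dat and Fintzen \cite{DF} deduce that the categories they define using Yu's characters are contained in those defined by Fargues and Scholze, with equality when $p\nmid|W|$. Without exhaustion, the reverse inclusion requires control of the parameters of the representations that Yu's construction misses.

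Our main result (Theorem~\ref{th:main}) is this converse. \emph{If $\pi$ is supercuspidal, $\nu_\pi$ is of Levi type, and $p$ is good for the centralizer of $\nu_\pi$, then $\pi$ arises from Yu's construction.} For non-supercuspidal $\pi$ we obtain a Kim--Yu type. Thus the condition $p\nmid|W|$ in the exhaustion theorem is replaced by a condition on the individual parameter, and the theorem applies, for instance, to $E_8$ with $p=3$, $5$ or $7$. When $p$ is good for $\alg G$, Yu's representations are exactly the supercuspidal representations whose parameter is of Levi type, so that the class is closed under moving within a packet or between inner forms (Corollary~\ref{cor:iff}). Bourgeois's question on restriction has a more elementary answer: if one component of $\pi|_H$ arises from Yu's construction, then so does $\pi$ (Theorem~\ref{th:restriction}).

Like \cite{CF}, the proof uses Feng's modular functoriality \cite{Fe} and Scholze's independence of $\ell$ \cite{Sch}. We first show that containing one of Yu's characters is a property that descends along cyclic base change (Theorem~\ref{th:descent}). We then show that a minimal counterexample to the main theorem is projective modulo every large prime $\ell$, and stays so after base change. For good $p$, and outside type $A$, this is incompatible with its minimal $K$-types. For bad $p$ we argue geometrically instead: a Chern class on the Hecke stack turns a deformation of the parameter into a non-trivial self-extension of the representation (Theorem~\ref{th:deform}).

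We assume throughout that $p\nmid|\pi_1(\alg G_\der)|$, which can be arranged by passing to a $z$-extension. We do not treat $p=2$. Nor do we treat parameters whose centralizer has $p$ as a bad prime. For absolutely simple $\alg G$, these are the central $\nu$ when $p$ is bad and, when $p=3$, those whose centralizer has a factor of type $E_6$ or $E_7$.

Section~\ref{sec:structure} contains the structure theory that we need. Section~\ref{sec:data} introduces wild data and their parameters and treats restriction to $H$. Descent is the subject of Section~\ref{sec:descent}, and the main theorem is proved in Section~\ref{sec:main}. The computation with Hecke operators is in the Appendix.

\section{Notation and Structure Theory}\label{sec:structure}

\subsection{Conventions}

The prime $p$ is odd. All reductive groups $\alg G$ are connected, split over a tame extension, and satisfy $p\nmid|\pi_1(\alg G_\der)|$. These conditions pass to tame twisted Levi subgroups. We write $q$ for the size of the residue field, $W_F\supset I_F\supset P_F$ for the Weil, inertia and wild inertia groups, and $I_F^r$ for the upper ramification groups. The valuation $\val$ of $F$ is extended to $\overline F$ and is used to index all Moy--Prasad filtrations. The enlarged building is $\B(\alg G,F)$, and $H_\alpha=d\alpha^\vee(1)$.

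Representations are smooth, with coefficients in $R=\overline{\mathbb Z}[1/p]$ unless stated otherwise. We regard $\mathbb C$ and $\Fl$, for $\ell\ne p$, as $R$-algebras. A character $\chi$ of an open pro-$p$ subgroup defines an idempotent $e_\chi$ of the Hecke algebra, and $V$ \emph{contains} $\chi$ if $e_\chi V\neq0$. Two such characters \emph{intertwine} if one agrees with a conjugate of the other on the intersection of their domains. A non-zero idempotent of the Hecke algebra over $R$ remains non-zero over $\mathbb C$ and over $\Fl$, since its coefficients generate a finitely generated idempotent ideal of $R$.

Fix a character $\psi$ of $F$ that is trivial on $\mathfrak p_F$ but not on $\mathcal O_F$. For $t>0$, an element $Y\in\g^*_{y,-t}$ defines a character $\psi_Y$ of the abelian group $G_{y,t/2+}/G_{y,t+}$. Suppose that $G_{y_i,t+}\subset J_i\subset G_{y_i,t/2+}$ and that $J_i$ corresponds to the lattice $\mathfrak j_i$, for $i=1,2$. As in \cite[Section 9]{Yu},
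\begin{equation}\label{eq:meet}
\psi_{Y_1}=\psi_{Y_2}\text{ on }J_1\cap J_2\iff (Y_1+\mathfrak j_1^\perp)\cap(Y_2+\mathfrak j_2^\perp)\neq\emptyset .
\end{equation}

We call $Y\in\g^*_{y,-t}$ \emph{degenerate} if $Y\in\g^*_{z,-t+}$ for some $z$. The same then holds at all points of the segment $(y,z]$, so degeneracy depends only on $Y+\g^*_{y,-t+}$. By the Bruhat--Tits fixed point theorem, it can be tested over any tame extension. By \eqref{eq:meet}, if $Y$ is non-degenerate then $\psi_Y|_{G_{y,t}}$ does not intertwine with the trivial character of any $G_{x,t}$. In particular, two non-degenerate characters that intertwine have the same depth.

If $Y\in\g^*_{y,-t}$ is fixed by a maximal torus $\alg T$ of $\alg G_{\overline F}$, then
\begin{equation}\label{eq:val}
\val Y(d\lambda(1))\geq -t\quad\text{for all }\lambda\in X_*(\alg T).
\end{equation}
Indeed, these values can be computed on any maximal torus of a Borel subgroup containing $\alg T$, and $y$ lies in the apartment of one such torus.

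\subsection{Adapted Elements}

Call $Z\in\g^*$ \emph{regular} if it is fixed by a maximal torus $\alg T_Z$ and $Z(H_\alpha)\ne0$ for all roots $\alpha$ of $\alg T_Z$. Regular elements are open and dense. The stabilizer of such an element is smooth with identity component $\alg T_Z$.

\begin{definition}
A regular element $Z$ is \emph{$t$-adapted} to a tame twisted Levi subgroup $\alg L\supset\alg T_Z$ if $\val Z(H_\alpha)>-t$ for the roots of $\alg L$ and $\val Z(H_\alpha)=-t$ for the other roots of $\alg G$.
\end{definition}

Note that $Z$ and $t$ determine $\alg L$. Write $\g=\fl\oplus\m$, where $\m$ is the sum of the non-trivial weight spaces of $Z(\alg L)^\circ$, and correspondingly $\g^*=\fl^*\oplus\m^*$. We call $X\in\Lie^*(\alg L/\alg L_\der)_{-t}$ \emph{generic} if $\val X(H_\alpha)=-t$ for all roots $\alpha$ outside $\alg L$. This is Yu's condition GE1. In that case, for $x\in\B(\alg L,F)$, every regular $Z\in X+\fl^*_{x,-t+}$ is $t$-adapted to $\alg L$. Indeed, the stabilizer of $Z$ in $\alg L$ has dimension at least the rank, so $\alg T_Z\subset\alg L$, and \eqref{eq:val} applies to $Z-X$.

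The next lemma extends \cite[Lemma 8.6]{Yu}.

\begin{lemma}\label{lem:adapted}
Let $Z\in\g^*_{y,-t}$ be $t$-adapted to $\alg L$.
\begin{enumerate}
\item[1)] The point $y$ lies in $\B(\alg L,F)$.
\item[2)] The map $\xi\mapsto\ad^*(\xi)Z$ is a bijection $\m_{y,a}\to\m^*_{y,a-t}$ for all $a$.
\item[3)] For $a>0$, every element of $Z+\fl^*_{y,-t+}+\m^*_{y,a-t}$ is conjugate under $(L,G)_{y,(2a,a)}$ to an element of $Z+\fl^*_{y,-t+}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For 1) and 2) we may assume that $\alg L$ is split. Let $x\in\B(\alg L,F)$ satisfy $Z\in\fl^*_{x,-t}$. The map in 2) sends $\m_{x,a}$ into $\m^*_{x,a-t}$. Since $\alg L$ acts trivially on $\det\m$, its determinant in a Chevalley basis is $\pm\prod Z(H_\alpha)$, the product being over the roots outside $\alg L$. This has valuation $-t\dim\m$, and those roots sum to zero, so 2) holds at $x$.

Let $\alg L\alg U$ be the parabolic subgroup defined by a cocharacter of $Z(\alg L)^\circ$, and use this cocharacter to grade $\g$ and filter $\alg U$. Write $y=ux$ with $u\in U$ and $x\in\B(\alg L,F)$. The $\fl^*$-component of $u^{-1}Z\in\g^*_{x,-t}$ is $Z$, so 2) holds at $x$. If $u\notin U_{x,0}$, we can multiply $u$ on the right by $U_{x,0}$ so that its lowest non-zero graded component $\xi$ is not in $\m_{x,0}$. The corresponding component of $u^{-1}Z$ is $-\ad^*(\xi)Z\notin\g^*_{x,-t}$, which is absurd. Hence $y=x$. Part 3) follows from 2) by successive approximation.
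\end{proof}

\begin{lemma}\label{lem:good}
Let $\alg G$ be simply connected, absolutely simple and not of type $A$, and let $p$ be good. Every regular non-degenerate $Z\in\g^*_{y,-t}$ is $t$-adapted to a proper tame twisted Levi subgroup $\alg L$. All regular elements of $Z+\fl^*_{y,-t+}$ are $t$-adapted to $\alg L$, and an element of $G$ conjugating one of them to another lies in $L$.
\end{lemma}

\begin{proof}
As $p$ is very good, an invariant form identifies $\g^*$ with $\g$, and $Z(H_\alpha)$ is a unit multiple of $d\alpha(Z)$. By \eqref{eq:val} we can rescale $Z$ by an element of valuation $t$ and reduce it to an element $\overline Z$ of $X^*(\alg T_Z)\otimes\overline{\mathbb F}_p$. The roots with $\overline Z(H_\alpha)=0$ form a Levi subsystem, whose Weyl group is the stabilizer of $\overline Z$ \cite{St}. This subsystem is Galois stable and defines $\alg L$. Wild inertia acts through $W$ and fixes $\overline Z$. It therefore acts trivially on the cocharacters of $Z(\alg L)^\circ$, so $\alg L$ is tame.

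Suppose that $\alg L=\alg G$. Extend scalars to split $\alg G$ and to close the residue field. The quotients $\g_{y,a}/\g_{y,a+}$, with $a$ taken modulo the value group, are then the pieces $\mathsf g_a$ of a grading of the Lie algebra $\mathsf g$ of the Chevalley group $\mathsf G$. The reductive quotient at $y$ is the subgroup $\mathsf G_0$ with Lie algebra $\mathsf g_0$. All eigenvalues of $\ad Z$ have valuation greater than $-t$, so the image $n\in\mathsf g_{-t}$ of $Z$ is nilpotent. Its orbit $\mathsf Gn$ is stable under scaling and has tangent space $[\mathsf g,n]$ \cite[Section 2]{Ja}. Following Vinberg, we note that $[\mathsf g,n]\cap\mathsf g_{-t}=[\mathsf g_0,n]$, so that $\mathsf G_0n$ is open in $\mathsf Gn\cap\mathsf g_{-t}$. Hence $0$ is in the closure of $\mathsf G_0n$, and $Z$ is degenerate by the Hilbert--Mumford criterion. Thus $\alg L\neq\alg G$.

On each weight space of $Z(\alg L)^\circ$ in $\g$, the rescaled eigenvalues of $\ad Z$ have a common residue. These residues determine $\overline Z$. They can be read from characteristic polynomials, so they are constant on $Z+\fl^*_{y,-t+}$. It follows that the regular elements of this coset are $t$-adapted to $\alg L$. An element conjugating one to another normalizes $\alg L$ and fixes $\overline Z$, so it lies in $\alg L$.
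\end{proof}

\section{Wild Data and Wild Parameters}\label{sec:data}

\subsection{The Datum}

We keep the part of Yu's datum that is visible on pro-$p$ subgroups. As in \cite{FiS}, we do not impose Yu's condition GE2.

\begin{definition}
A \emph{wild datum} $\Psi=(\vec{\alg G},\vec\phi)$ consists of:
\begin{enumerate}
\item[W1)] a tame twisted Levi sequence $\alg G^0\subsetneq\dots\subsetneq\alg G^d=\alg G$;
\item[W2)] characters $\phi_i$ of $(\alg G^i/\alg G^i_\der)(F)_{0+}$, $0\le i\le d$, such that for $i<d$ the character $\phi_i$ is represented at its depth $r_i$ by an element $X_i$ that is generic for $\alg G^i\subset\alg G^{i+1}$, and $0<r_0<\dots<r_{d-1}$.
\end{enumerate}
\end{definition}

For $x\in\B(\alg G^0,F)$ we have Yu's groups
\begin{gather*}
J^{i+1}=(G^i,G^{i+1})_{x,(r_i,r_i/2)},\qquad J^{i+1}_+=(G^i,G^{i+1})_{x,(r_i,r_i/2+)},\\
K_x=G^0_{x,0+}J^1_+\cdots J^d_+,
\end{gather*}
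and his character $\theta_x=\prod\widehat\phi_i$ of $K_x$ \cite[Section 4]{Yu}. The characters at two points agree on the intersection of their domains.

Let $\alg S\subset\alg G^0$ be a maximal torus, split over a tame extension $E$, whose apartment contains $x$. Set $\theta=\prod\phi_i|_{S_{0+}}$. Let $r_\alpha$ be the depth of $\theta\circ N_{E/F}\circ\alpha^\vee$ on $1+\mathfrak p_E$, or $0$ if this character is trivial. The root systems of the $\alg G^i$ are the sets $\{\alpha:r_\alpha\leq r\}$, and $K_x$ is the group attached to the concave function $\alpha\mapsto r_\alpha/2+$. The character $\theta_x$ is the unique one that extends $\theta$ and is trivial on $G^0_\der\cap K_x$ and on each $G^{i+1}_\der\cap(G^i,G^{i+1})_{x,(r_i+,r_i/2+)}$. So $(K_x,\theta_x)$ depends only on $(\alg S,\theta,x)$. Its formation commutes with products, with tame Weil restriction, and with intersection with a twisted Levi subgroup containing $\alg S$ or a connected subgroup containing $\alg G_\der$.

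Conversely, a pair $(\alg S,\theta)$ comes from a wild datum as soon as all the sets $\{\alpha:r_\alpha\leq r\}$, $r\ge0$, are Levi subsystems. This is Howe factorization \cite[Section 3.6]{Ka}. Explicitly, put $r_{-1}=0$ and suppose that $\phi_d,\dots,\phi_{i+1}$ have been divided out. The restriction of what remains to $S_{r_{i-1}+}$ is trivial on the norms of the coroots of $\alg G^i$. As $p\nmid|\pi_1(\alg G^i_\der)|$, it factors through $\alg G^i/\alg G^i_\der$, and $\phi_i$ is any extension.

\subsection{The Parameter}

A \emph{wild parameter} is a conjugacy class of continuous homomorphisms $\nu:P_F\to\wG$. Since $P_F$ is pro-$p$, this notion is the same over $\mathbb C$ and over $\Fl$. By \cite{FS,Sch} (see also \cite{DF}), the Bernstein center of $G$ over $R$ contains orthogonal idempotents $e_\nu$ such that an irreducible representation $\pi$ over $\mathbb C$ or $\Fl$ has $\nu_\pi=\nu$ if and only if $e_\nu\pi=\pi$. The map $\pi\mapsto\nu_\pi$ is compatible with products, Weil restriction, parabolic induction, and morphisms that induce an isomorphism of adjoint groups \cite[Theorem I.9.6]{FS}.

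\begin{definition}
We say that $\nu$ is \emph{of Levi type} if the centralizer of $\nu(I_F^r)$ in $\wG$ is a Levi subgroup for all $r>0$. We say that $\nu$ is \emph{admissible} if, for all $r>0$, the preimage of $\nu(I_F^r)Z(\wG)$ in $\wG_\simc$ has a Levi subgroup of $\wG_\simc$ as its centralizer.
\end{definition}

Parameters of Levi type are admissible. The converse holds when $p\nmid|\pi_1(\wG_\der)|$, for example when $Z(\alg G)$ is a torus. Admissibility depends only on the image of $\nu$ in the adjoint group. An admissible $\nu$ takes values in a maximal torus, so $\nu^a$ is defined for $a\in\mathbb Z_p^\times$, and it has the same centralizers as $\nu$.

The Langlands correspondence for $\alg S$ attaches to a pair $(\alg S,\theta)$ a wild parameter $P_F\to\widehat S\subset\wG$. For the pair of a wild datum we denote it by $\nu_\Psi$. It does not depend on $\alg S$, since it factors through $Z(\wG^0)$. The correspondence for tame tori preserves depth \cite{Yu2}. Hence $\alpha^\vee$ is trivial on the image of $I_F^r$ if and only if $r_\alpha<r$, and the stabilizer in $W$ of the parameter on $I_F^r$ is that of $\theta\circ N_{E/F}$ on $\alg S(E)_r$. This has two consequences. A pair with admissible parameter comes from a wild datum. Moreover, by descending induction on $i$, all the $X_i$ satisfy GE2 if and only if $\nu_\Psi$ is of Levi type.

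\begin{definition}
A wild datum $\Psi$ is \emph{admissible} if $\nu_\Psi$ is. An irreducible representation is \emph{essentially tame} if it contains $\theta_x$ for some admissible $\Psi$ and some $x$.
\end{definition}

\subsection{Yu's Construction and Restriction to $H$}

Each of Yu's representations contains $\theta_x$ for a wild datum satisfying GE2, because characters of $G^i$ are trivial on $(G^i_\der)_{x,0+}$ \cite[Lemma 3.5.1]{Ka}. The converse is the last step in the exhaustion arguments of \cite{Kim,Fi}; see also \cite{Con} for supercuspidal representations. We recall why it needs no further condition on $p$.

\begin{proposition}\label{prop:yu}
Let $\pi$ be an irreducible complex representation containing $\theta_x$ for a wild datum satisfying GE2. Then $\pi$ contains a Kim--Yu type, and its supercuspidal support arises from Yu's construction applied to restrictions of the $\phi_i$.
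\end{proposition}

\begin{proof}
Extend $\phi_i$ to $G^i$, and absorb $\phi_d$ into $\phi_{d-1}$ if its depth is at most $r_{d-1}$. Among the points $x$ at which $\pi$ contains $\theta_x$, choose one whose facet in $\B(\alg G^0,F)$ has maximal dimension. Let $\kappa$ be Yu's tensor product of Heisenberg--Weil representations of $G^0_xJ^1\cdots J^d$. Its restriction to $G^0_{x,0+}J^1\cdots J^d$ is the only irreducible representation containing $\theta_x$. So $e_{\theta_x}\pi\simeq\kappa\otimes U$ for a representation $U$ of $G^0_x/G^0_{x,0+}$.

For $x'$ near $x$, the group $N=G^0_{x',0+}/G^0_{x,0+}$ is the unipotent radical of a parabolic subgroup of the reductive quotient, and every such radical occurs. The groups $J^i_+$ at $x'$ define $N$-stable isotropic subspaces $\mathcal W_i\subset J^i/J^i_+$, and $N$ acts trivially on $\mathcal W_i^\perp/\mathcal W_i$. By \cite[Theorem 2.4]{Ge}, the $p$-group $N$ acts trivially on the $\mathcal W_i$-fixed vectors of the Weil representation. Thus $\kappa$ contains $\theta_{x'}$, and so does $\pi$ if $U^N\neq0$. By maximality, $U$ is cuspidal. Taking $N=1$, we may also move $x$ into general position in its facet. The product of $\kappa$ with a component of $U$ then gives a Kim--Yu type in $\pi$, and the last assertion is \cite[Theorem 7.5]{KY}.
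\end{proof}

Now let $\alg H$ be a closed connected $F$-subgroup containing $\alg G_\der$. Over $\mathbb C$ or $\Fl$, an irreducible representation of $G$ restricts to a finite sum of conjugate irreducible representations of $H$, and every irreducible representation of $H$ occurs in this way \cite{HV}.

\begin{lemma}\label{lem:extend}
Let $V$ be a representation of $G$. If $V|_H$ contains the character $\theta^H_x$ of a wild datum for $\alg H$, then $V$ contains $\theta_x$ for a wild datum for $\alg G$ that restricts to it. The same holds with $\alg G_\simc$ in place of $\alg H$.
\end{lemma}

\begin{proof}
Extend $\theta^H$ to $S_{0+}$. This does not change the $r_\alpha$, so we obtain a wild datum whose character $\theta_x$ extends $\theta_x^H$. The quotient $K_x/(K_x\cap H)$ embeds in $(\alg G/\alg H)(F)_{0+}$. Hence $V$ contains the product of $\theta_x$ with a character of this abelian group, which we absorb into $\phi_d$. Finally, $\alg G_\simc\to\alg G_\der$ has degree prime to $p$, so it identifies the pro-$p$ groups involved.
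\end{proof}

\begin{theorem}\label{th:restriction}
Let $\pi$ be an irreducible supercuspidal complex representation of $G$. If one component of $\pi|_H$ arises from Yu's construction, then so does $\pi$.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:extend}. A Weyl group element that fixes the reduction of $X_i$ also fixes the reduction of its restriction to $\Lie(\alg H)$. So GE2 passes from $\alg H$ to $\alg G$, and Proposition~\ref{prop:yu} applies.
\end{proof}

Cotner and Feng compute the Fargues--Scholze parameters of Yu's representations on inertia \cite[II, Theorem 10.1.1]{CF}. We use only the restriction of their result to $P_F$: a representation $\pi$ constructed from a Yu datum with underlying wild datum $\Psi$ has $\nu_\pi=\nu_\Psi$.

\begin{corollary}\label{cor:CF}
If an irreducible representation $\pi$ over $\mathbb C$ or $\Fl$ contains $\theta_x$ for an admissible $\Psi$, then $\nu_\pi=\nu_\Psi$.
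\end{corollary}

\begin{proof}
The claim is that $e_\nu e_{\theta_x}=0$ for $\nu\ne\nu_\Psi$, so we can work over $\mathbb C$. Embed $\alg G$ in a tame group with the same derived group whose center is a torus. By Lemma~\ref{lem:extend} we may replace $\alg G$ by this group. Then $\Psi$ satisfies GE2, and we apply Proposition~\ref{prop:yu} and \cite{CF}.
\end{proof}

\begin{remark}
The converse of Theorem~\ref{th:restriction} fails, because GE2 can be lost on restriction. Let $E/F$ be unramified of degree $p$. Take the representation of $\mathrm{GL}_p(F)$ attached to a character of $E^\times$ of depth one whose leading term $a$ satisfies $a^q=a+1$. The centralizer of the image of $I_F^1$ in $\mathrm{PGL}_p$ is a torus extended by a $p$-cycle. So no component of the restriction to $\mathrm{SL}_p(F)$ arises from Yu's construction.
\end{remark}

\section{Descending Data}\label{sec:descent}

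\subsection{Main Theorem}

Let $E/F$ be a cyclic extension of degree $n$ prime to $p$, with Galois group $\Gamma$. We allow $E=F$. Over $E$ we use the additive character $\psi\circ n^{-1}\mathrm{Tr}_{E/F}$.

\begin{theorem}\label{th:descent}
Let $V\neq0$ be a representation of $G$. Assume the following: whenever $\chi$ is a $\Gamma$-invariant character of a $\Gamma$-stable open pro-$p$ subgroup $J\subset\alg G(E)$ and $V$ contains $\chi|_{J^\Gamma}$, the character $\chi$ intertwines with a character of an admissible wild datum over $E$. Then $V$ contains a character of an admissible wild datum over $F$.
\end{theorem}

We build the datum one step at a time, as in \cite{Fi}. Given $\Psi$ and $0\le t<r_0$, where $r_0=\infty$ if $d=0$, set $K_{y,t+}=G^0_{y,t+}J^1_+\cdots J^d_+$. For $t>0$, define $K_{y,t}$ in the same way. We say that $V$ contains $\Psi$ \emph{at level $t$} if it contains $\theta_y|_{K_{y,t+}}$ for some $y$. For $Y\in\g^{0,*}_{y,-t}$, we regard $\psi_Y$ as a character of $K_{y,t}/K_{y,t+}=G^0_{y,t}/G^0_{y,t+}$. The proof requires two lemmas.

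\begin{lemma}\label{lem:move}
Suppose that $V$ contains the character $\theta_y\psi_Y$ of $K_{y,t}$. If $y'\in\B(\alg G^0,F)$ is close enough to $y$ and $Y\in\g^{0,*}_{y',-t}$, then $V$ contains the character $\theta_{y'}\psi_Y$ of $K_{y',t}$.
\end{lemma}

\begin{proof}
The group $\mathcal J=G^0_{y,t}J^1\cdots J^d$ normalizes $\theta_y\psi_Y$. By genericity, the commutator pairing on $\mathcal J/K_{y,t}=\bigoplus J^i/J^i_+$ is non-degenerate \cite[Lemma 11.1]{Yu}. So the representation of $\mathcal J$ induced from $\theta_y\psi_Y$ is isotypic. We have $K_{y',t}\subset\mathcal J$, and the two characters agree on $K_{y,t}\cap K_{y',t}$. The Mackey decomposition gives the result.
\end{proof}

A wild datum with $\theta\neq1$ has a \emph{leading term} $(\alg L,r,X)$. Here $r$ is the depth of $\theta$, and $\alg L$ is $\alg G^{d-1}$ if $d>0$ and $r=r_{d-1}$, and is $\alg G$ otherwise. The element $X$ is generic for $\alg L\subset\alg G$ and non-degen\-er\-ate by \eqref{eq:val}, and $\theta_x=\psi_X$ on $(L,G)_{x,(r,r/2+)}$. The second lemma is in the spirit of the comparison of data in \cite{HM}.

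\begin{lemma}\label{lem:compare}
Let $\Psi$ and $\Psi'$ be wild data over the same field. Let $\chi$ be either the character $\theta_y\psi_Y$ of $K_{y,t}$ or the character $\theta_y$ of $K_y$, and suppose that $\chi$ intertwines with $\theta'_x$. In the first case, $\psi_Y|_{G^0_{y,t}}$ intertwines in $G^0$ with a character of a wild datum for $\alg G^0$. In the second case, $\nu_\Psi=\nu_{\Psi'}$.
\end{lemma}

\begin{proof}
We may assume that the characters agree on the intersection of their domains and, after twisting both, that $\phi_d=1$. If $d=0$, the first case is clear, and in the second case $\theta'=1$ because leading terms are non-degenerate.

Let $d>0$, and let $(\alg L,r,X)$ be the leading term of $\Psi$, so that $\alg L=\alg G^{d-1}$. By non-degeneracy, $\Psi'$ has a leading term $(\alg L',r,X')$ of the same depth. By \eqref{eq:meet}, the sets
$$X+\fl^*_{y,-r+}+\m^*_{y,-r/2}\qquad\text{and}\qquad X'+\fl'^*_{x,-r+}+\m'^*_{x,-r/2}$$
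meet. They are open, so they share a regular element $Z$. By Lemma~\ref{lem:adapted}(3), $Z$ is $r$-adapted to both ${}^j\alg L$ and ${}^{j'}\alg L'$, for some $j\in(L,G)_{y,(r,r/2)}$ and $j'\in(L',G)_{x,(r,r/2)}$. These two subgroups are therefore equal. Now $j$ normalizes $\chi$ and $j'$ normalizes $\theta'_x$. After conjugating $\Psi'$ by $j^{-1}j'$, the characters still agree and $\alg L'=\alg L$. Restrict both characters to $L$ and use induction on $d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:descent}]
A wild datum $\Psi$ over $F$ has a $\Gamma$-invariant extension $\Psi_E$, with characters $(\phi_i\circ N_{E/F})^{1/n}$ and parameter $\nu_\Psi^{1/n}$. If $V$ contains $\Psi$ at level $0$, then the hypothesis and Lemma~\ref{lem:compare} show that $\Psi_E$ is admissible, and we are done.

The trivial datum occurs in $V$ at some level. If $\Psi$ occurs at some level, then it occurs at a least level $t$. Indeed, the set of suitable pairs $(y,t)$ is closed, because $K_{y,t+}\subset K_{y',t'+}$ for $(y',t')$ near $(y,t)$, and $G^0$ acts cocompactly on its building. Suppose that $t>0$. We will find another datum at a smaller level, and show that $t$ is the depth of a character of a tame torus of dimension at most the rank of $\alg G$. Such depths form a discrete set, so the process ends at level $0$.

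The representation $V$ contains a character $\theta_y\psi_Y$ of $K_{y,t}$, and we may take $Y$ regular in $\g^{0,*}$. By Lemma~\ref{lem:move} and the minimality of $t$, the element $Y$ is non-degenerate. Apply the hypothesis and Lemma~\ref{lem:compare} to the invariant extension of this character. We obtain a leading term $(\alg L,t,X')$ for $\alg G^0_E$ and a regular element
$$Z\in\bigl(Y+\g^{0,*}(E)_{y,-t+}\bigr)\cap\bigl(X'+\g^{0,*}(E)_{x,-t+}\bigr).$$
By Lemma~\ref{lem:adapted}(3) we can conjugate $(\alg L,X')$ so that $Z\in X'+\fl^*(E)_{x,-t+}$. Then $Z$ is $t$-adapted to $\alg L$, so $y\in\B(\alg L,E)$. After a further conjugation of $(\alg L,X',x,Z)$ by $\alg G^0(E)_{y,0+}$, we have $Y\in Z+\fl^*(E)_{y,-t+}$. Thus $Y-X'$ is degenerate for $\alg L$, and $Y$ is $t$-adapted to $\alg L$.

Since $Y$ is defined over $F$, so is $\alg L$. For $\gamma\in\Gamma$, applying \eqref{eq:val} to $Y-X'$ and $Y-\gamma X'$ shows that $X'-\gamma X'$ lies in $\Lie^*(\alg L/\alg L_\der)(E)_{-t+}$. We may therefore replace $X'$ by its average $X$, which is defined over $F$. It represents a character $\phi$ of $(\alg L/\alg L_\der)(F)_{0+}$ of depth $t$. As $Y-X$ is degenerate, there are points $y'\in\B(\alg L,F)$ arbitrarily close to $y$ with $Y-X\in\fl^*_{y',-t+}$. By Lemma~\ref{lem:move}, $V$ contains the character $\theta_{y'}\psi_X$ of $K_{y',t}$.

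If $\alg L=\alg G^0$, replacing $\phi_0$ by $\phi_0\phi$ gives a datum at a smaller level. Otherwise, $V$ contains an extension $\theta_{y'}\psi_{Z'}$ to $G^0_{y',t/2+}K_{y',t}$, with $Z'\in X+\g^{0,*}_{y',-t+}$. Conjugation by $G^0_{y',0+}$ preserves $\theta_{y'}$, so by Lemma~\ref{lem:adapted}(3) we may assume that $Z'\in X+\fl^*_{y',-t+}$. Then $\psi_{Z'}=\psi_X$ on $(L,G^0)_{y',(t,t/2+)}$. Adjoining $(\alg L,\phi)$ to $\Psi$ gives a datum at a smaller level.
\end{proof}

\subsection{The Essentially Tame Direct Factor}

When $p$ is not a torsion prime for $\alg G$ or $\wG$, direct factors of the following kind are constructed in \cite{DF}.

\begin{corollary}\label{cor:idempotent}
There is an idempotent $\et$ in the Bernstein center over $R$ such that, for every $V$, the subrepresentation $\et V$ is generated by the spaces $e_{\theta_x}V$ attached to admissible wild data. If $\et e_\chi\ne0$, then $\chi$ intertwines with one of these $\theta_x$.
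\end{corollary}

\begin{proof}
Let $V'$ be the subrepresentation that these spaces generate, and let $V''$ be the largest subrepresentation containing no such $\theta_x$. Then $V'$ is a quotient of $\bigoplus\cInd_{K_x}^Ge_{\theta_x}V$, and $V/V''$ embeds in $\prod\Ind_{K_x}^Ge_{\theta_x}V$. By the Mackey decomposition, a character occurring in $V'$ or $V/V''$ intertwines with some $\theta_x$. By Theorem~\ref{th:descent} with $E=F$, every non-zero subquotient of $V'$ or $V/V''$ contains some $\theta_x$. Hence $V'\cap V''=0$ and $V/(V'+V'')=0$. The decomposition $V=V'\oplus V''$ is functorial.
\end{proof}

\section{Characterizing Yu's Representations}\label{sec:main}

\subsection{Main Theorem}

\begin{theorem}\label{th:main}
Let $\pi$ be an irreducible representation of $G$ over $\mathbb C$ or $\Fl$. Assume that $\nu_\pi$ is admissible and that $p$ is good for $C_{\wG}(\nu_\pi)^\circ$. Then $\pi$ is essentially tame.

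If moreover $\pi$ is complex and $\nu_\pi$ is of Levi type, then $\pi$ contains a Kim--Yu type, and it arises from Yu's construction if it is supercuspidal.
\end{theorem}

The second paragraph follows from the first. Indeed, the datum has parameter $\nu_\pi$ by Corollary~\ref{cor:CF}, so it satisfies GE2, and Proposition~\ref{prop:yu} applies. Corollary~\ref{cor:CF} also gives the following consequences.

\begin{corollary}\label{cor:iff}
Let $p$ be good for $\alg G$. An irreducible supercuspidal complex representation $\pi$ arises from Yu's construction if and only if $\nu_\pi$ is of Levi type. If two such representations of inner forms of $\alg G$ have the same wild parameter, then either both or neither arise from Yu's construction.
\end{corollary}

\begin{corollary}
For $\nu$ as in Theorem~\ref{th:main}, the direct factor of the category of smooth $R$-representations cut out by $e_\nu$ is generated by the projective objects $\cInd_{K_x}^G\theta_x$ attached to the wild data with parameter $\nu$.
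\end{corollary}

For the rest of the section, $\nu$ satisfies the two hypotheses of Theorem~\ref{th:main}. We set
$$w_\nu=e_\nu(1-\et),$$
and we must show that $w_\nu=0$. This may be checked over $\mathbb C$ or over any $\Fl$.

\subsection{Brauer Homomorphisms and Base Change}

Let $k=\Fl$, and let $\sigma$ be an automorphism of order $\ell\neq p$ of a reductive group, with connected reductive fixed subgroup $\alg H$. Restriction of $\sigma$-invariant $k$-valued functions to $H$ is a homomorphism $\Br$ of Hecke algebras \cite{TV}. For an invariant character $\chi$ of $J$, it sends $e_\chi$ to $e_{\chi|J^\sigma}$. It extends to invariant elements $z$ of the Bernstein center, with $\Br(zf)=\Br(z)\Br(f)$.

Feng \cite[Theorem 1.3.1 and Section 1.4.2]{Fe} proves for every $\ell\ne p$ that, up to a Frobenius twist of the coefficients, $\Br$ is compatible with Fargues--Scholze parameters through a homomorphism of $L$-groups. On maximal tori, this homomorphism is dual to the $\sigma$-norm. For tame groups its cocycle is trivial on $P_F$, as one sees by applying Feng's theorem and Corollary~\ref{cor:CF} to the trivial representations. We need two cases. In both, $\rho$ is an irreducible $k$-representation of the fixed group.
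\begin{enumerate}
\item[B1)] Let $\sigma$ generate the Galois group of a cyclic extension $E/F$ of degree $\ell$, acting on $\alg G(E)$. If $\nu_\rho$ is admissible and $\mu=\nu_\rho^{1/\ell}$, then $\Br(e_\mu)\rho=\rho$.
\item[B2)] Let $\sigma$ be conjugation by an element of $G$ whose centralizer $\alg H$ is a tame twisted Levi subgroup. If $\mu$ is the composite of $\nu_\rho$ with $\widehat H\subset\wG$, then $\Br(e_\mu)\rho=\rho$.
\end{enumerate}

\begin{lemma}\label{lem:basechange}
Let $E/F$ be cyclic of prime degree $\ell\ne p$, and let $\mu=\nu^{1/\ell}$, regarded as a wild parameter over $E$. Let $\chi$ be an invariant character of a $\sigma$-stable open pro-$p$ subgroup $J\subset\alg G(E)$. If $w_\nu e_{\chi|J^\sigma}\neq0$, then $w_\mu e_\chi\ne0$. In particular, $w_\nu\neq0$ implies $w_\mu\neq0$.
\end{lemma}

\begin{proof}
Choose an irreducible $k$-representation $\rho=w_\nu\rho$ containing $\chi|_{J^\sigma}$. If $\Br(\et)$ acted on $\rho$ by $1$, then $\rho$ would satisfy the hypothesis of Theorem~\ref{th:descent}, by Corollary~\ref{cor:idempotent}, and would be essentially tame. So $\Br(\et)\rho=0$. By B1), $\Br(w_\mu)\rho=\rho$, and hence $\Br(w_\mu e_\chi)\neq0$.
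\end{proof}

Call an extension \emph{accessible} if it is a tower of cyclic extensions of prime degrees different from $p$. By the lemma, a counterexample to Theorem~\ref{th:main} persists over every accessible extension. There are tame extensions that lie in no accessible extension, but the following is enough for our purposes.

\begin{lemma}\label{lem:tower}
Let $\Phi$ be an irreducible root system not of type $A$, and let $\mathcal Y$ be the rational orthogonal complement of a proper Levi subsystem $\Phi'$. Suppose that $W_F/P_F$ acts on $\mathcal Y$ by restrictions of automorphisms of $(\Phi,\Phi')$. There are arbitrarily large primes $\ell$ for which, after an accessible extension, Frobenius has an eigenvalue on $\mathcal Y^{I_F}$ whose order equals the order of $q$ modulo $\ell$.
\end{lemma}

\begin{proof}
For $m\in\{2,3,5\}\setminus\{p\}$, adjoining the $m$th roots of unity and then an $m$th root of a uniformizer is accessible, because $p$ is odd. We may thus assume that inertia acts through a cyclic group $\langle\gamma\rangle$ of order prime to $30$. We claim that $\mathcal Y^\gamma\ne0$.

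If $\Phi$ is classical and not $D_4$, then $\gamma$ permutes a basis of $\mathcal Y$ up to sign. Having odd order, it fixes a non-zero vector. In the other cases either $\gamma=1$, or $\Phi$ is $E_7$ or $E_8$ and $\gamma$ is induced by a Coxeter element of a subsystem $A_6$. If $\mathcal Y^\gamma=0$, then $\Phi'$ spans the orthogonal complement of $A_6$, which has dimension $1$ or $2$ respectively. But the roots orthogonal to $A_6$ have rank $0$ or $1$ respectively. This proves the claim.

Let $b$ be the order of an eigenvalue of Frobenius on $\mathcal Y^\gamma$, and let $n$ be a large prime. By Zsigmondy's theorem there is a prime $\ell$ modulo which $q$ has order $nb$, and necessarily $\ell>n$. Pass to the unramified extension of degree $n$.
\end{proof}

\subsection{A Minimal Counterexample}

\begin{proposition}\label{prop:projective}
Let $\alg G$ be simply connected and absolutely simple, and assume Theorem~\ref{th:main} for its proper tame twisted Levi subgroups.
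\begin{enumerate}
\item[1)] Every irreducible representation $\pi=w_\nu\pi$ over $\mathbb C$ or $\Fl$ is cuspidal.
\item[2)] If $\ell>|W|$, every irreducible $\Fl$-representation $\pi=w_\nu\pi$ is projective, both for $G$ and for each compact open subgroup.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\alg H$ be a proper tame twisted Levi subgroup, and let $\rho$ be an irreducible representation of $H$ whose wild parameter maps to $\nu$. A maximal torus of $C_{\wG}(\nu)^\circ$ containing $Z(\widehat H)^\circ$ lies in $\widehat H$. The centralizers attached to $\nu_\rho$ are therefore intersections of Levi subgroups with a common maximal torus, and $\nu_\rho$ satisfies the hypotheses of Theorem~\ref{th:main}. So $\rho$ contains the character $\theta_x^H$ of a pair $(\alg S,\theta)$, whose parameter is $\nu_\rho$ by Corollary~\ref{cor:CF}. As a pair for $\alg G$ it has parameter $\nu$. It thus defines an admissible wild datum for $\alg G$, with $\theta_x|_{K_x\cap H}=\theta_x^H$.

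1) If $\pi$ is not cuspidal, apply this to an irreducible quotient $\rho$ of a proper Jacquet module $\pi_U$. The group $K_x$ has an Iwahori decomposition, and $\theta_x$ is trivial on its two unipotent factors. By Jacquet's lemma, $e_{\theta_x}\pi\to e_{\theta_x^H}\pi_U$ is surjective. So $\pi$ is essentially tame, a contradiction.

2) Let $s\in G$ have order $\ell$. Its centralizer $\alg H$ is a proper twisted Levi subgroup \cite{St}. Wild inertia acts on the cocharacters of a maximal torus of $\alg H$ through elements of $W$ fixing $s$, that is, through the Weyl group of $\alg H$. So $\alg H$ is tame. If $\Br(w_\nu)\rho\ne0$ for an irreducible $\rho$, then $\nu_\rho$ maps to $\nu$ by B2). The character $\theta_x$ found above is normalized by $s\in S$, and $\Br(w_\nu e_{\theta_x})\rho\neq0$. This contradicts $w_\nu e_{\theta_x}=0$. Hence $\Br(w_\nu)=0$ for every such $s$.

Let $\mathcal K$ be a compact open subgroup, $K$ an open normal pro-$p$ subgroup, and $Q$ a Sylow $\ell$-subgroup of $\mathcal K$. The function $w_\nu e_K$ is invariant under conjugation by $Q$, and we have shown that $Q$ acts freely on its support. So it is the sum of the $Q$-conjugates of a $K$-bi-invariant function. For any $V=w_\nu V$, Higman's criterion now shows that $V^K$ is projective over $Q$, and hence over $\mathcal K/K$. Thus $V$ is projective over $\mathcal K$. Tensoring $V$ with the chain complex of the building gives a finite projective resolution over $G$.

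By 1), the representations $w_\nu\cInd_K^Gk$ and $w_\nu\Ind_K^Gk$ are cuspidal. The first therefore has finite length, and the second consists of compactly supported functions \cite[Chapter II]{Vi}, so they are equal. It follows that finitely generated projective objects in the image of $w_\nu$ are injective. A finite resolution of $\pi$ by such objects splits, so $\pi$ is projective.
\end{proof}

For good primes, the contradiction will come from the next proposition.

\begin{proposition}\label{prop:defect}
In the situation of Lemma~\ref{lem:good}, let $s\in Z(\alg L)(F)$ have prime order $\ell\ne p$. An irreducible $\Fl$-representation $\pi$ containing $\psi_Z|_{G_{y,t}}$ is not projective over $\langle s\rangle$.
\end{proposition}

\begin{proof}
Let $J=(L,G)_{y,(t,t/2)}$, $J_+=(L,G)_{y,(t,t/2+)}$ and $\chi=\psi_Z|_{J_+}$. The representation $\pi$ contains some extension of $\psi_Z|_{G_{y,t}}$ to $G_{y,t/2+}$, so it contains $\chi$ by Lemma~\ref{lem:adapted}(3). By Lemma~\ref{lem:adapted}(2), there is a unique irreducible representation $\omega$ of $J$ containing $\chi$.

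We claim that the Hecke algebra $\mathcal H(G,\omega)$ is supported on $JLJ$, and that each double coset supports a space of dimension at most one (compare \cite[Sections 9 and 12]{Yu}). By \eqref{eq:meet} and Lemma~\ref{lem:adapted}(3), a double coset that intertwines $\chi$ contains an element $g$ for which $Z+\fl^*_{y,-t+}$ and its $g$-conjugate share a regular element $Z_1$. By Lemma~\ref{lem:good}, $g\in L$. For both $z=y$ and $z=gy$, the lattices $\m_{z,t/2}$ and $\m_{z,t/2+}$ are dual under $\psi(Z_1([\cdot,\cdot]))$. So the images of $J\cap{}^gJ$ and $J\cap{}^gJ_+$ in $J/J_+$ are orthogonal complements. The ${}^g\chi$-eigenspace of $J\cap{}^gJ_+$ in $\omega$ is therefore irreducible under $J\cap{}^gJ$, and the same holds with the roles of $\omega$ and ${}^g\omega$ exchanged. Every intertwining operator factors through these two eigenspaces, which proves the claim.

Extend $\omega$ to $J\rtimes\langle s\rangle$. This defines an element $T_s\in\mathcal H(G,\omega)$ supported on $sJ$, with $T_s^\ell=1$. Conjugation by $T_s$ preserves each of the lines just described, and it acts trivially on them because the characteristic is $\ell$. So $T_s$ is central, and it acts by $1$ on the simple module $\Hom_J(\omega,\pi)$. The direct summand $e_\chi\pi$ of $\pi|_{\langle s\rangle}$ is thus a sum of copies of $\omega$. As $\dim\omega$ is prime to $\ell$, it is not projective.
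\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
We use induction on the number of roots, for all $F$ at once. There is nothing to prove for a torus. By Lemma~\ref{lem:extend} we may assume that $\alg G$ is simply connected. Using products and Weil restriction, we may assume that it is absolutely simple. Suppose that $w_\nu\ne0$.

\emph{Case 1 ($\alg G$ is of type $A$):} After a quadratic extension, $G=\mathrm{SL}_m(D)$ for a central division algebra $D$. An irreducible complex representation $\pi=w_\nu\pi$ is supercuspidal by Proposition~\ref{prop:projective}. It occurs in a supercuspidal representation $\pi'$ of $\mathrm{GL}_m(D)$, and $\nu_{\pi'}$ is a sum of characters. For this group, the Fargues--Scholze parameter is the semisimplification of the classical one \cite{HKW,LH}. By \cite{BH} and the invariance of endo-classes under the Jacquet--Langlands correspondence \cite{Do}, the endo-class of $\pi'$ is tame. So $\pi'$ arises from Yu's construction \cite{MY}, and $\pi$ is essentially tame, a contradiction.

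\emph{Case 2 ($\alg G$ is not of type $A$ and $p$ is good):} Representations of depth zero contain the trivial datum. By \cite{MP}, we therefore have $w_\nu e_\chi\neq0$ for some $\chi=\psi_Z|_{G_{y,t}}$, with $t>0$ and $Z$ regular and non-degenerate. Let $\alg L$ be given by Lemma~\ref{lem:good}, and apply Lemma~\ref{lem:tower} to $X_*(Z(\alg L)^\circ)\otimes\mathbb Q$. After an accessible extension, the maximal unramified subtorus of $Z(\alg L)^\circ$ has a rational point $s$ of prime order $\ell>|W|$. By Lemma~\ref{lem:basechange}, we still have $w_\nu e_\chi\ne0$ once $\nu$ is replaced by a power. So some irreducible $\Fl$-representation $\pi=w_\nu\pi$ contains $\chi$. Propositions~\ref{prop:projective} and~\ref{prop:defect} now contradict each other.

\emph{Case 3 ($p$ is bad):} The group $\alg G$ is exceptional, and after a quadratic extension it is an inner form of a split group. Set $\alg G'=(\alg G\times\alg G_m)/\mu_3$ in type $E_6$, and $\alg G'=\alg G$ otherwise. Then $w_{\nu'}\neq0$ for some lift $\nu'$ of $\nu$ to $\wG'$. This lift is of Levi type, since $p\nmid|\pi_1(\wG'_\der)|$. Its centralizer $\wM$ is a proper Levi subgroup, since $p$ is good for $\wM$.

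All extensions of $\nu'$ to $W_F$ induce the same action of $W_F/P_F$ on $Z(\wM)$, and this action is unchanged when $\nu'$ is replaced by a power prime to $p$. By Lemmas~\ref{lem:tower} and~\ref{lem:basechange}, we may assume that for some large $\ell$ there is a non-zero $z\in\Lie(Z(\wM)\cap\wG'_\der)$ over $\Fl$ on which $W_F$ acts by the cyclotomic character. Let $\pi'=w_{\nu'}\pi'$ be an irreducible $\Fl$-representation of $G'$. By Lemma~\ref{lem:extend} and Proposition~\ref{prop:projective}, its restriction to $G$ is projective. This contradicts Theorem~\ref{th:deform}.
\end{proof}

\appendix
\section{Appendix: A Computation on Hecke Operators}

Let $\alg G$ be one of the groups $\alg G'$ of Case 3. Thus $\alg G$ is an inner form of a split group, $\alg G_\der$ is simply connected of exceptional type, and $\alg G/\alg G_\der$ is trivial or $\alg G_m$. Let $k=\Fl$, where $\ell\ne p$ is sufficiently large in terms of the root system.

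\begin{theorem}\label{th:deform}
Let $\pi$ be an irreducible $k$-representation of $G$ such that $\wM=C_{\wG}(\nu_\pi)$ is a Levi subgroup. Suppose that $W_F$ acts by the cyclotomic character on some non-zero $z\in\Lie(Z(\wM)\cap\wG_\der)$. Then $\pi|_{G_\der}$ is not projective.
\end{theorem}

We use the following results of \cite[Chapters II, VI, IX and X]{FS}. The diamond $\Div^1$ is proper and cohomologically smooth, with dualizing complex $k(1)[2]$, where $k(1)$ is the cyclotomic character. The Satake sheaves $\mathcal S_V$ on the local Hecke stack are universally locally acyclic. Sheaves on the local Hecke stack with legs in $(\Div^1)^I$ act on $D(\Bun_G\times(\Div^1)^I,k)$, compatibly with convolution and base change. The resulting Hecke operators $T_V$ take $D=D(\Bun_G,k)$ to $W_F$-equivariant objects of $D$. They extend to an action $*$ of perfect complexes on the stack of $L$-parameters, in which $T_V$ is the action of the universal $W_F$-equivariant vector bundle $\mathcal V$. Finally, representations of $G$ embed fully faithfully in $D$.

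\subsection{A Commutation Relation}

Let $\lambda$ be the coroot of the highest root of $\alg G$, which can be chosen to be defined over $F$ \cite{Ti}. Let $V$ be the representation of $\wG_{\mathrm{ad}}$ with highest weight $\lambda$. For a representation $V'$ of $\wG_{\mathrm{ad}}$, fusion identifies the two convolutions over $(\Div^1)^2$:
$$\mathcal F=\mathcal S_{V,1}\star\mathcal S_{V',2}\simeq\mathcal S_{V',2}\star\mathcal S_{V,1}.$$
Let $i$ denote the inclusion of the diagonal. An element $\Omega\in\End_{\wG}(V\otimes V')=\End(i^*\mathcal F)$ defines a Gysin morphism
$$\Gys(\Omega):\mathcal F\to i_*i^*\mathcal F\xrightarrow{\ \Omega\ }i_*i^*\mathcal F\to\mathcal F(1)[2].$$
The following relation is suggested by the role of the determinant line bundle in the equivariant Satake equivalence \cite{Gi,BF}.

\begin{proposition}\label{prop:casimir}
There is a morphism $\eta:\mathcal S_V\to\mathcal S_V(1)[2]$ such that, for all $V'$,
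$$\eta\star1-1\star\eta=\Gys(\Omega),$$
where $\Omega$ is a fixed non-zero multiple of the Casimir tensor of $\widehat\g=\Lie(\wG_{\mathrm{ad}})$.
\end{proposition}

\begin{proof}
The highest root is the only root $\alpha$ with $\langle\alpha,\lambda\rangle\geq2$. So the Schubert cell of $\lambda$ is a torsor under a line bundle on a flag variety. Its Thom class has compact support along the fibers and is equivariant. It therefore defines a class $c\in H^2(-,k(1))$ on the closure of the stratum of $\lambda$ in the local Hecke stack. Let $\eta$ be the cup product with $c$.

Off the diagonal, the Hecke stack is a product, and both $\eta\star1$ and $1\star\eta$ are canonically identified with $\eta\boxtimes1$. Their difference thus factors canonically through $i_*i^!\mathcal F(1)[2]$. By local acyclicity, $i^!\mathcal F(1)[2]=i^*\mathcal F$. The factorization is therefore an element $\Omega_{V'}\in\End_{\wG}(V\otimes V')$, natural in $V'$, and the difference is $\Gys(\Omega_{V'})$.

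Now move $\mathcal S_{V,1}$ past $\mathcal S_{V',2}\star\mathcal S_{V'',2}$ one factor at a time. Off the diagonal, all three positions of $\eta$ are identified with the same morphism $\eta\boxtimes1$. It follows that $\Omega_{V'\otimes V''}=\Omega_{V'}+\Omega_{V''}$. By the Tannakian description of the Lie algebra, the $\Omega_{V'}$ come from one element $\Omega\in(\End(V)\otimes\widehat\g)^{\wG}$. In exceptional types and for large $\ell$, the adjoint representation occurs once in $\End(V)$. So $\Omega$ is a multiple of the Casimir tensor.

It remains to show that $\Omega\ne0$. For a line bundle $\mathcal L$ and a leg $D_1$, consider the modification $\lambda(\mathcal L)\dashrightarrow\lambda(\mathcal L(D_1))$. The class $c$ pulls back to the Euler class of the line bundle above, on which the torus acts by the highest root or its inverse. This is $\pm2c_1(\mathcal L|_{D_1})$ plus a class independent of $\mathcal L$. Take $V'=V$, and pull back along the section $\lambda(\mathcal O)\dashrightarrow\lambda(\mathcal O(D_1+D_2))$ over $(\Div^1)^2$. Both convolution maps are isomorphisms over this section, with intermediate bundles $\lambda(\mathcal O(D_1))$ and $\lambda(\mathcal O(D_2))$, and $\mathcal F$ has rank one there. Hence $\eta\star1-1\star\eta$ pulls back to $\pm2c_1(\mathcal O(D_2)|_{D_1})$. Fixing $D_2$ at a geometric point, we obtain $\pm2$ times the class of a point on the Fargues--Fontaine curve. This is non-zero by the Kummer sequence, since a point generates the Picard group $\mathbb Z$.
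\end{proof}

\subsection{Deforming the Parameter}

\begin{proof}[Proof of Theorem~\ref{th:deform}]
Let $\nu=\nu_\pi$. The stack $\mathcal X=\{\varphi:\varphi|_{P_F}=\nu\}/\wM$ is open and closed in the stack of parameters. Let $D_\nu$ be the corresponding direct factor of $D$, which contains $\pi$. Let $\beta\in Z^1(W_F,k(1))$ be the Kummer cocycle of a uniformizer. Since $\wM$ centralizes $z$, the formula
$$w\mapsto(1+\epsilon\beta(w)z)\varphi(w)$$
defines a first-order deformation of the universal parameter on $\mathcal X$. It gives a $W_F$-equivariant self-extension $\mathcal V_\epsilon$ of $\mathcal V$, and hence a morphism $u:T_V\to T_V[1]$ on $D_\nu$.

For $A\in D_\nu$, form the partial trace of $u\eta$ over $\Bun_G\times\Div^1$:
$$A\to T_{V^*}T_VA\xrightarrow{\ T_{V^*}(u\eta)\ }T_{V^*}T_VA(1)[3]\to A(1)[3].$$
Integration over $\Div^1$ gives a morphism $\delta_A:A\to A[1]$. This is a morphism of exact $k$-linear functors of stable $\infty$-categories. It is compatible with base change, so it is also defined on $W_F$-equivariant objects.

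We compare $\delta_{T_VA}$ with $T_V(\delta_A)$. They differ by moving a second leg past the first. The unit, the counit and $u$ commute with the fusion isomorphisms. By Proposition~\ref{prop:casimir}, the difference is therefore the integral over the first leg of the partial trace of $u\circ\Gys(\Omega)$. Integration cancels the Gysin morphism and leaves the partial trace of $(u\otimes1)\Omega$ on the diagonal. Since the trace form of $V$ is non-degenerate on $\widehat\g$, the partial trace of $(z\otimes1)\Omega$ is a non-zero multiple of $z$. After rescaling $\delta$, we obtain
\begin{equation}\label{eq:leibniz}
\delta_{T_VA}=T_V(\delta_A)+u
\end{equation}
as morphisms of $W_F$-equivariant objects.

Suppose now that $\pi|_{G_\der}$ is projective. Then
$$\Ext^1_G(\pi,\pi)=H^1(G/G_\der,\End_{G_\der}(\pi))=\Hom(G/G_\der,k),$$
because $G/G_\der$ is abelian and acts on $\End_{G_\der}(\pi)$ through a quotient of exponent dividing $3$, with invariants $k$. So $\delta_\pi$ is the cup product with a class pulled back from $\Bun_{G/G_\der}$. This cup product commutes with $T_V$, as $V$ is trivial on $Z(\wG)$. Subtracting it from $\delta$ preserves \eqref{eq:leibniz}, and so we may assume that $\delta_\pi=0$.

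Let $B=T_V\pi$, and let $\Xi$ be the fiber of $\delta$, an exact $k$-linear functor which is an extension of the identity by itself. By \eqref{eq:leibniz}, there is an equivariant isomorphism of extensions $\Xi(B)\simeq\mathcal V_\epsilon*\pi$. Once the action of $W_F$ is forgotten, the right-hand side is $B\oplus\epsilon B$. Writing $\Xi(f)=f+\epsilon\,\partial f$ then defines a $k$-linear derivation $\partial$ of $\End_D(B)$ such that
$$\partial w=\beta(w)zw\qquad\text{for all }w\in W_F.$$

Choose $\tau\in I_F$ with $\beta(\tau)\neq0$. It commutes with $z$. Let $a\neq0$ be an eigenvalue of the semisimple element $z$ on $V$, and let $P$ be the projector onto the eigenbundle $\mathcal V_a$. The rank of $\mathcal V_a$ is less than $\ell$, so $\mathcal O_{\mathcal X}$ is a summand of $\mathcal V_a^*\otimes\mathcal V_a$. Thus $P\neq0$ in $\End_D(B)$.

Let $f$ be the monic polynomial of least degree with $Pf(\tau)=0$. The coefficients of the characteristic polynomial of $\tau$ on $\mathcal V$ are functions on $\mathcal X$. They act on $\pi$, and hence on $B$, by scalars. By the Cayley--Hamilton theorem, $f$ exists and $1\leq\deg f\leq\dim V<\ell$. Apply $\partial$ to $Pf(\tau)=0$ and multiply on the right by $P$. This gives
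$$a\beta(\tau)\,\tau Pf'(\tau)=0.$$
Since $f'\neq0$, this contradicts the minimality of $f$.
\end{proof}

\end{document}
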